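# Least Fixed Points of Random-Cluster Dynamics: Sampling the Ferromagnetic Ising Model in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that samples from the ferromagnetic Ising model on any graph with $n$ vertices and $m$ edges in time $\widetilde O(m+n^{4/3})$. The bound is uniform over all temperatures, couplings and consistent external fields, zero field included. It also holds for the random-cluster model with $1\le q\le 2$. The best previous bound was $\widetilde O(m+n^2)$, at constant temperature [Feng–Guo–Zhang, 2026].

The algorithm does not run a Markov chain to equilibrium. It draws a short sequence of random-cluster updates and outputs the least configuration that this sequence maps to itself. We prove that for any monotone system this least fixed point is an accurate sample once the sequence is longer than the relaxation times along an annealing path, by a logarithmic factor. No warm start or entropy inequality is needed, and the path appears only in the analysis. We compute the fixed point in near-linear time, and we bound the relaxation times by localizing along the exploration of a cluster.

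## 1 Introduction

The ferromagnetic Ising model can be sampled in polynomial time on both sides of its phase transition, and a basic question is how small the polynomial can be. Let $G=(V,E)$ have $n$ vertices and $m$ edges. Given *edge activities* $\beta_e\ge1$ and *external fields* $\lambda_v\in(0,1]$, the Gibbs distribution is
$$\pi(\sigma)\propto\prod_{e=uv\in E}\beta_e^{\mathbf 1[\sigma_u=\sigma_v]}\prod_{v\in V}\lambda_v^{\sigma_v},\qquad \sigma\in\{0,1\}^V .$$

The *random-cluster model* with couplings $J_e\ge0$ and cluster weight $q$ is
$$\mu_J(S)\propto q^{k(S)}\prod_{e\in S}(\mathrm e^{J_e}-1),\qquad S\subseteq E,$$
where $k(S)$ is the number of connected components, or *clusters*, of $(V,S)$. We call $W=\sum_eJ_e$ the *total coupling*.

Sampling from $\pi$ reduces in linear time to the case $q=2$ [ES88]. Put $J_e=\log\beta_e$ and join a new vertex to each $v$ with coupling $\log(1/\lambda_v)$. Draw $S\sim\mu_J$, give spin $0$ to the cluster of the new vertex, and give every other cluster an independent uniform spin.

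The first polynomial-time sampler is due to Jerrum and Sinclair [JS93] and Randall and Wilson [RW99]. Near-linear time is known when the fields are bounded away from $1$ [CZ23]. In that regime, Chen, Ju, Miao, Yin and Zhang [CJM+26] proved that the Swendsen–Wang dynamics mixes in $O((\beta\Delta)^{4/\delta^2}\log n)$ steps for $\lambda\le1-\delta$ and maximum degree $\Delta$. These bounds give nothing at zero field, where the phase transition occurs.

At zero field, Miao [Mia26] obtained near-linear time up to and at the tree uniqueness threshold. For arbitrary graphs and temperatures, the fastest sampler is that of Feng, Guo and Zhang [FGZ26], which takes time $\widetilde O_\beta(m+n^2)$ for every constant $\beta>1$. We go below quadratic time.

**Theorem 1.1 (Main theorem).** *There is an algorithm that, given a graph $G$, couplings $J_e\ge0$, a cluster weight $q\in[1,2]$ and $\varepsilon\in(0,1/2)$, outputs a sample within total variation distance $\varepsilon$ of $\mu_J$ in time*
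$$O\big(m\log^3n+n^{4/3}\log^5(n/\varepsilon)\big).$$
*The implied constant is absolute. The same bound holds for the Ising distribution $\pi$ with any $\beta_e\ge1$ and $\lambda_v\in(0,1]$.*

**Remark 1.2.** To our knowledge, this is the first subquadratic sampler for the ferromagnetic Ising model at all temperatures, even on graphs of bounded degree. It runs in near-linear time whenever $m\ge n^{4/3}$. The temperature may depend on $n$, so the theorem includes the critical scaling $\beta=1+\Theta(1/\Delta)$ of dense graphs, which the theorem of [FGZ26] does not cover.

Theorem 1.1 is not a mixing-time bound. It leaves open near-linear time on sparse graphs, and also the conjecture that the Swendsen–Wang dynamics always mixes in $O(n^{1/4})$ steps, as it does on the complete graph [LNNP14].

### 1.1 Least-fixed-point sampling

After a preprocessing step that reduces $W$ to $O(n\log(n/\varepsilon))$, the algorithm is as follows. Here $T=\widetilde O(W^{1/3})$, and edges with $J_e=0$ are deleted.

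- **(Throw)** On a circle of length $2T$, give each edge $e$ independent Poisson processes of *births*, at rate $J_e$, and *deaths*, at rate $J_e/(\mathrm e^{J_e}-1)$. The *arc* of a birth runs from that birth to the next death on the same edge. It is the whole circle if there is no such death.
- **(Close)** Declare each birth *free* independently with probability $1/q$, and accept the free births. Then repeatedly accept any birth whose edge has its endpoints joined by a path of edges that each have an accepted arc covering the time of that birth.
- **(Output)** Return the set of edges that have an accepted arc covering time $0$.

The births and deaths drive a random-cluster Markov chain for time $2T$, so they define a random increasing map on $2^E$. The output is the least fixed point of this map. Its correctness is an instance of a general theorem about monotone systems.

**Condition 1 (Monotone annealing path).** The distributions $\mu_0,\dots,\mu_L$ on $2^E$ and the jointly defined random maps $\Phi^1,\dots,\Phi^L:2^E\to2^E$ satisfy the following.

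1. $\mu_0$ is the point mass at $\varnothing$, and $\mu_{i-1}(S)\le B\mu_i(S)$ for all $i\ge1$ and all $S$.
2. $\Phi^i(S)$ has the law at time $T$ of a continuous-time single-site chain started at $S$. This chain is reversible for $\mu_i$, has relaxation time at most $\tau$, and adds elements at total rate at most $W$.
3. $\Phi^i(S)\subseteq\Phi^j(S')$ whenever $i\le j$ and $S\subseteq S'$.

**Theorem 1.3 (The least fixed point is a sample).** *Assume Condition 1, and let $(\Psi^i)$ be an independent copy of $(\Phi^i)$. The least fixed point $S^*$ of $\Psi^L\circ\Phi^L$ satisfies*
$$\mathrm D_{\mathrm{TV}}\big(\mathrm{Law}(S^*),\mu_L\big)\le 6LB\tau W\,\mathrm e^{-T/\tau}.$$

Only the last chain is used to define $S^*$, and the length of the path affects $T$ only through its logarithm. For local spin systems the theorem has the following consequence.

**Corollary 1.4.** *Let $\mu$ be a monotone Markov random field on $\{0,1\}^V$, on a graph of bounded degree, with single-site conditional probabilities bounded below by a constant. Suppose we are given $\tau\ge1$ that bounds the relaxation time of the Glauber dynamics, run at rate one per vertex, under every pinning of vertices to $0$. Then $\mu$ can be sampled to accuracy $\varepsilon$ in expected time $O(n\tau\log(n\tau/\varepsilon))$.*

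The usual conversion of a spectral gap into a mixing time gives $O(n^2\tau)$.

### 1.2 A Poincaré inequality along the path

To apply Theorem 1.3 we need the relaxation time at every temperature. Write $D_eF(S)=F(S\cup\{e\})-F(S)$.

**Theorem 1.5.** *There is an absolute constant $C_0$ such that, for every multigraph, all couplings, every $q\in[1,2]$ and every $F:2^E\to\mathbb R$,*
$$\mathbf{Var}_{\mu_J}[F]\le C_0(1+W)^{1/3}\sum_{e\in E}J_e\,\mathbb E_{\mu_J}\big[(D_eF)^2\big].$$

The assumption $q\le2$ enters through the fact that a Bernoulli variable of mean $1/q$ is not skewed to the right. This controls third moments, and Hölder's inequality then produces the exponent $1/3$.

### 1.3 Related work

**Sampling the ferromagnetic Ising model.** Polynomial mixing of the random-cluster and Swendsen–Wang dynamics at $q=2$ was proved in [GJ18] and extended to fields in [FGW23]. The closest work is [FGZ26], which proves an $O(nm\log m)$ mixing time and introduces the contraction of highly connected subgraphs. Our preprocessing step is a weighted version of theirs.

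**Monotone chains and reuse of randomness.** Coupling from the past [PW96] waits until all starting states have coalesced, which takes at least the mixing time. Neal's circular coupling [Nea17] closes a trajectory into a loop by reusing its randomness, and its guarantee assumes that the initial run coalesces with a stationary one. We use the same loop without that assumption. Salez [Sal23] relates the spectral gap of a monotone chain to contraction of couplings. Ganguly and Gheissari [GG26] combine weak Poincaré inequalities with censoring, releasing vertices in successive stages. Editing a stored trajectory appears in [FHSY21]. Our data structure adapts the division of time used for offline dynamic graph problems [Epp94].

**Localization and cluster exploration.** Revealing open edges at a Poisson rate is a localization scheme in the sense of [CE22]. It underlies the field dynamics [CFYZ21] and the Swendsen–Wang denoising process of [CJM+26]. We reveal edges in the order of a cluster exploration, as in [AKN87, DRT19], and we use the partial coloring of [CM98]. At $q=2$, the sign in Lemma 6.2 is the GHS inequality [GHS70]. Representing a change of measure by an adapted control follows the idea of Föllmer's drift; see [Leh13].

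## 2 Preliminaries

Running times count arithmetic operations, elementary functions and uniform random reals at unit cost. The letter $C$ denotes an absolute constant that may change from line to line.

### 2.1 Single-site chains

Consider a continuous-time chain on $2^E$ that changes one element at a time and is reversible for $\mu$. Let $\alpha_e(S)$ be the rate at which it adds $e\notin S$, and let $P_t$ be its semigroup. Its Dirichlet form is
$$\mathcal E(F,H)=\sum_e\mathbb E_\mu[\alpha_e\,D_eF\,D_eH].$$
Its relaxation time is at most $\tau$ if $\mathbf{Var}_\mu[F]\le\tau\,\mathcal E(F,F)$ for all $F$. In that case, expanding in eigenfunctions gives
$$\mathcal E(P_tF,F)\le \mathrm e^{-t/\tau}\mathcal E(F,F).\tag{1}$$

An increasing map $\Xi$ on $2^E$ has a least fixed point, namely the limit of $\varnothing\subseteq\Xi(\varnothing)\subseteq\Xi^2(\varnothing)\subseteq\cdots$. It is contained in every $S$ with $\Xi(S)\subseteq S$.

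### 2.2 The colored random-cluster model

Graphs may have loops and parallel edges. Throughout, $q\in[1,2]$ and $r=1/q\in[1/2,1]$. Given all other edges, the probability that $e$ is closed lies between
$$\mathrm e^{-J_e}\quad\text{and}\quad \frac{q}{\mathrm e^{J_e}-1+q}\le \mathrm e^{-J_e/2}.\tag{2}$$
By the FKG inequality, increasing functions are nonnegatively correlated under $\mu_J$ [Gri06].

Fix a *root* $o\in V$ and draw $S\sim\mu_J$. Give the cluster of $o$ color $1$. Independently give every other cluster color $1$ with probability $r$, and color $0$ otherwise. Let $\sigma\in\{0,1\}^V$ be the coloring, and let $\Sigma$ consist of $\sigma$ together with the open edges between vertices of color $0$.

**Fact 2.1.**

1. *Given $\Sigma$, edges with both endpoints of color $1$ are open independently with probabilities $1-\mathrm e^{-J_e}$, and bichromatic edges are closed.*
2. *The weight of $\Sigma$ is $\exp(\sum_{e=uv}J_e\sigma_u\sigma_v)$ times a factor that does not involve the couplings at $o$. In particular, for $a\in\mathbb R_{\ge0}^V$, adding coupling $a_v$ between $o$ and each $v$ tilts the law of $\Sigma$ by $\mathrm e^{a\cdot\sigma}$.*
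3. *$\mathbb E[\sigma_v]\ge1/2$ and $\mathrm{Cov}(\sigma_u,\sigma_v)\ge0$ for all $u,v$.*

*Proof.* A compatible pair $(S,\sigma)$ has weight proportional to $(q-1)^{k_0}\prod_{e\in S}(\mathrm e^{J_e}-1)$, where $k_0$ counts clusters of color $0$. This gives the first item. Summing over the edges between vertices of color $1$ gives the second.

For the third, the covariance given $S$ is nonnegative, and $\mathbb E[\sigma_v\mid S]=r+(1-r)\mathbf 1[v\leftrightarrow o]$ is increasing in $S$. Apply the law of total covariance and FKG. ∎

### 2.3 Point processes

We use two standard facts [Bré81]. Let $N$ be a counting process with bounded intensity $x_t$ on a bounded time interval.

First, every square-integrable martingale in the filtration of $N$ is a constant plus an integral against $\mathrm dN_t-x_t\,\mathrm dt$.

Second, let $\xi<1$ be bounded and predictable. Then
$$f=\prod_{t:\,\mathrm dN_t=1}(1-\xi_t)\cdot\exp\Big(\int\xi_tx_t\,\mathrm dt\Big)\tag{3}$$
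is the density of a probability measure under which $N$ has intensity $(1-\xi_t)x_t$.

Suppose $0\le\xi<1$ and $\int\xi^2x\,\mathrm dt\le b$ almost surely, and let $k\ge2$. Comparing $f^k$ with the density (3) for $1-(1-\xi)^k$, and using $(1-\xi)^k-1+k\xi\le\binom k2\xi^2$, gives
$$\mathbb E[f^k]\le\exp\Big(\tbinom k2\,b\Big).\tag{4}$$

## 3 Barriers to Sampling from a Cold Start

**From a spectral gap to a sample.** Take $W\approx n$, so that one unit of time costs about $n$ updates. Theorem 1.5 gives relaxation time $n^{1/3}$. From a fixed start, the spectral bound loses a further factor of about $n$, for a total of $n^{7/3}$. This is slower than [FGZ26]. Simulated annealing keeps the chain warm, but it needs about $\sqrt n$ stages even for a product measure [ŠVV09], and so stops at $n^{11/6}$.

**Entropy methods.** The usual way to remove these losses is to prove entropy contraction. A localization scheme does this by exponentiating the integral of a worst-case stability rate. With a field, the rate in [CJM+26] is of order $\delta^{-2}$, which is why $\delta^{-2}$ appears in the exponent of their bound. At zero field no rate with a small integral is known.

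**A barrier case for monotone chains.** Condition 1 does not imply fast mixing. Let $E=\{1,\dots,n\}$. Add $j$ at rate $2$ if $j=1$ or $j-1$ is present, and remove $j$ at rate $1$ if $j+1$ is absent. Let the $i$th chain add only elements $j\le i$. On initial segments these chains are biased random walks, and Condition 1 holds with $B=3$ and $\tau=O(1)$. Yet the last chain needs time $\Omega(n)$ to approach equilibrium from $\varnothing$.

**Our solution.** We anneal with the same randomness at every stage. The spectral gap implies that a block of updates sends almost all stationary states to a single state. Two independent blocks can therefore be reused alternately without errors compounding.

Because the randomness is reused, the whole space–time trajectory increases from one stage to the next. Each update changes its outcome at most once over all stages, so the total cost is that of one stage. The trajectory ends at the least fixed point, which can be computed without reference to the stages.

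## 4 Least-Fixed-Point Sampling

The proof of Theorem 1.3 rests on the following lemma.

**Lemma 4.1 (Coalescence from the spectral gap).** *Let $\Phi=\Phi^i$ be as in Condition 1. Let $X,X'\sim\mu_i$ be independent of each other and of $\Phi$. Then*
$$\mathbf{Pr}[\Phi(X)\ne\Phi(X')]\le\eta:=2\tau W\mathrm e^{-T/\tau}.$$

*Proof of Theorem 1.3.* For $1\le i\le L$, draw $X_i,X_i'\sim\mu_i$, all independent of each other and of the maps. Set
$$Y_i=\Phi^i(X_i),\qquad Z_i=\Psi^i(X_i'),\qquad Z_0=\varnothing .$$
Both $Y_i$ and $Z_i$ have law exactly $\mu_i$. Every $Z_j$ is independent of $(\Phi^i,X_i)$, and $Y_i$ is independent of $(\Psi^i,X_i')$. Lemma 4.1 and $\mu_{i-1}\le B\mu_i$ therefore give
$$\mathbf{Pr}[\Phi^i(Z_{i-1})\ne Y_i]\le B\eta,\qquad \mathbf{Pr}[\Psi^i(Y_i)\ne Z_i]\le\eta,\qquad \mathbf{Pr}[\Phi^L(Z_L)\ne Y_L]\le\eta .$$
With probability at least $1-3LB\eta$, none of these events occurs for any $i$. We show that in this case $S^*=Z_L$, which proves the theorem.

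We have $Z_0\subseteq S^*$. If $Z_{i-1}\subseteq S^*$, then by monotonicity
$$Z_i=\Psi^i(\Phi^i(Z_{i-1}))\subseteq\Psi^L(\Phi^L(S^*))=S^*.$$
Hence $Z_L\subseteq S^*$. On the other hand, $\Psi^L(\Phi^L(Z_L))=\Psi^L(Y_L)=Z_L$. So $Z_L$ is a fixed point, and it contains $S^*$. ∎

*Proof of Lemma 4.1.* Fix $\Phi$. Let $\varphi_e(S)=\mathbf 1[e\in\Phi(S)]$ and $H(S)=|S|$. Since $\varphi_e$ is Boolean and increasing, all its differences lie in $\{0,1\}$. Thus $\mathcal E(\varphi_e,\varphi_e)=\mathcal E(\varphi_e,H)$, and
$$\mathbf{Pr}[\Phi(X)\neq\Phi(X')\mid\Phi]\le\sum_e2\,\mathbf{Var}_{\mu_i}[\varphi_e]\le2\tau\,\mathcal E\Big(\sum_e\varphi_e,\,H\Big).$$
The right side is linear in $\sum_e\varphi_e=|\Phi(\cdot)|$, whose average over $\Phi$ is $P_TH$. By (1), the probability is at most $2\tau\,\mathrm e^{-T/\tau}\mathcal E(H,H)$. Finally, $\mathcal E(H,H)\le W$. ∎

*Proof of Corollary 1.4.* Order the vertices, and let $\mu_i$ be $\mu$ with all vertices after the $i$th pinned to $0$. Drive all the chains by common clocks and uniform variables, with a pinned vertex always updated to $0$. Condition 1 holds with $L=W=n$ and $B=O(1)$, so $T=O(\tau\log(n\tau/\varepsilon))$ suffices.

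Arrange the $O(nT)$ updates on a circle. The outcome of each is an increasing function of the most recent outcomes at its neighbors, and a vertex that is never updated has value $0$. Start with all outcomes $0$, evaluate every update once, and re-evaluate an update whenever one of its inputs changes. This reaches the least fixed point. Each outcome changes at most once and each update has $O(1)$ inputs, so the expected cost is $O(nT)$. ∎

## 5 Sampling in Subquadratic Time

Theorem 1.1 follows from three lemmas.

**Lemma 5.1 (Correctness).** *For a suitable $T=O\big((1+W)^{1/3}\log((2+W)/\varepsilon)\big)$, the output of the algorithm in Section 1.1 is within total variation distance $\varepsilon$ of $\mu_J$.*

**Lemma 5.2 (Computing the closure).** *Given $M$ births with their arcs, step (Close) can be carried out in time $O(M\log^2(M+2))$.*

**Lemma 5.3 (Reducing the total coupling).** *In time $O(n+m\log^3n)$ one can contract a set of edges so that the random-cluster distribution on $2^E$ changes by at most $\varepsilon$ in total variation, and the non-loop edges have total coupling $O(n\log(n/\varepsilon))$.*

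*Proof of Theorem 1.1.* Apply Lemma 5.3 with error $\varepsilon/3$. Loops are independent of all other edges, so we sample them directly. On the remaining edges, run the algorithm with error $\varepsilon/3$.

The number $M$ of births is Poisson with mean $2TW=O(n^{4/3}\log^{7/3}(n/\varepsilon))$. By a Chernoff bound, it exceeds $4TW+\log(3/\varepsilon)$ with probability at most $\varepsilon/3$. In that case we abort and output $\varnothing$.

The births can be generated and sorted in time $O(m+M\log M)$. The arcs depend only on the first death in each gap between cyclically consecutive births of an edge, which costs one exponential variable per birth. Lemma 5.2 now gives the stated running time. ∎

### 5.1 The closure is the least fixed point

*Proof of Lemma 5.1.* Define a chain from the births and deaths. A death on $e$ closes $e$. A birth on $e$ *succeeds*, and opens $e$, if it is free or if the endpoints of $e$ are currently connected.

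For $e\notin S$, the rate $\alpha_e(S)$ is $J_e$ if the endpoints are connected and $J_e/q$ otherwise. Its ratio to the death rate is $\mu_J(S\cup\{e\})/\mu_J(S)$, so the chain is reversible for $\mu_J$. By Theorem 1.5, its relaxation time is at most $\tau=2C_0(1+W)^{1/3}$.

Assume $W>0$ and let $L=\lceil W\rceil$. Let $\mu_i$ and the $i$th chain use the couplings $(i/L)J$. Birth rates increase with $i$ and death rates decrease. We may therefore use nested Poisson processes with common free marks, and every event then preserves the inclusions required by Condition 1.

If $Z$ is the normalizing constant, then (2) gives
$$\partial_{J_e}\log Z=\frac{\mu_J(e\in S)}{1-\mathrm e^{-J_e}}\le1.$$
The unnormalized weights increase with $i$, so $\mu_{i-1}\le \mathrm e^{W/L}\mu_i\le \mathrm e\,\mu_i$. Thus Condition 1 holds with $B=\mathrm e$.

Let $\Xi=\Psi^L\circ\Phi^L$ be the map that runs the last chain once around the circle. By Theorem 1.3, it remains to show that the output $S_{\mathrm{out}}$ equals the least fixed point $S^*$ of $\Xi$.

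Run the chain from $S_{\mathrm{out}}$. At all times, every open edge has an accepted arc covering the current time. Indeed, an arc ends only at a death, which closes its edge. Moreover, a successful birth is free or has its endpoints joined by open edges, so it is accepted. Hence $\Xi(S_{\mathrm{out}})\subseteq S_{\mathrm{out}}$, and so $S^*\subseteq S_{\mathrm{out}}$.

Now run the chain from $S^*$, which gives a periodic trajectory. An edge is open throughout the arc of any successful birth on it. By induction on the order of acceptance, every accepted birth is successful. Hence $S_{\mathrm{out}}\subseteq S^*$. ∎

### 5.2 Computing the closure

Accepting one arc changes the graph at many times. We must find the newly acceptable births without visiting all of those times.

*Proof of Lemma 5.2.* Build a balanced binary tree whose leaves are the births in time order. The births covered by an arc form at most two intervals of leaves. Split these into $O(\log M)$ maximal subtrees, and *store* the arc at their roots. An arc then covers a birth exactly when it is stored on the path from that leaf to the top of the tree.

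For a node $I$, let $V_I$ contain the endpoints of all arcs stored in its subtree and of all births at its leaves. The nodes storing one arc have $O(\log M)$ ancestors in total, so
$$\sum_I|V_I|=O(M\log M).$$

Let $\mathcal P_I$ be the partition of $V_I$ given by connectivity through accepted arcs stored at $I$ or its ancestors. Cutting a connecting path at the arcs stored at $I$ shows that $\mathcal P_I$ is generated by the accepted arcs stored at $I$ and the restriction to $V_I$ of the parent's partition. A non-free birth is acceptable exactly when its endpoints lie in one class at its leaf.

Maintain each $\mathcal P_I$ by union–find, starting from singletons. For each child $I'$ of $I$, every class records one of its members in $V_{I'}$, if it has any. The operation $\mathrm{Merge}(I,u,v)$ does nothing if $u$ and $v$ are already in one class. Otherwise it does the following.

1. It unites their classes.
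2. For each child $I'$ at which both classes recorded members $u'$ and $v'$, it calls $\mathrm{Merge}(I',u',v')$.
3. If $I$ is a leaf whose birth has just become acceptable, it adds that birth to a queue.

The queue initially holds the free births and the births on loops. To accept a birth from the queue, call Merge on its endpoints at every node that stores its arc. By the description of $\mathcal P_I$ above, this maintains all the partitions. The queue therefore empties exactly when (Close) terminates.

There are $O(M\log M)$ direct calls to Merge. At most $\sum_I|V_I|$ calls unite two classes, and each of these makes at most two further calls. Every call costs $O(\log M)$, including dictionary lookups. ∎

### 5.3 Reducing the total coupling

Regard the couplings as edge weights. The *strength* $k_e$ of an edge is the largest minimum-cut weight of an induced subgraph containing it. We use two known results.

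- In time $O(m\log^3n)$ one can compute $\tilde k_e\le k_e$ with $\sum_eJ_e/\tilde k_e=O(n)$ [BK15].
- If every cut of a weighted graph on at most $n$ vertices has weight at least $k>0$, then for $j\ge1$ at most $n^{2j}$ cuts have weight at most $jk$ [Kar99].

*Proof of Lemma 5.3.* We follow [FGZ26]. Let $k=2\log(2n^5/\varepsilon)$. Identify the endpoints of every edge with $\tilde k_e\ge k$, keeping the edge as a loop. The non-loop edges have total coupling at most $k\sum_eJ_e/\tilde k_e=O(kn)$.

The maximal induced subgraphs of $G$ with minimum cut at least $k$ are vertex-disjoint, and they contain all the contracted edges. Let $\mathcal G$ be the event that each of them is connected by its own open edges. By (2), a cut of weight $w$ is entirely closed with probability at most $\mathrm e^{-w/2}$, in both the original and the contracted model. In both models, therefore, $\mathcal G$ fails with probability at most
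$$n\sum_{j\ge1}n^{2(j+1)}\mathrm e^{-jk/2}\le\varepsilon .$$
On $\mathcal G$ the contraction does not change the number of clusters, so the two models agree when conditioned on $\mathcal G$. ∎

## 6 The Poincaré Inequality via Cluster Exploration

### 6.1 The exploration process

Consider the colored model with root $o$, and view each edge $e$ as an interval of length $J_e$. By Fact 2.1 we may generate $S$ as follows. Given $\Sigma$, place unit-rate Poisson points on the edges whose endpoints both have color $1$, and open such an edge if it contains a point.

Start with $R=\{o\}$. Repeatedly choose, by any rule depending on the past, an unscanned edge $e$ with an endpoint in $R$, and call its other endpoint $v(e)$. Scan all of $e$ at unit speed, and add $v(e)$ to $R$ when a point is seen. The process stops at a time $\zeta\le W$, and $R$ is then the cluster of $o$.

Let $e_t$ be the edge being scanned at time $t$, let $N_t$ count the points seen, and let $\mathbb E_t$ denote expectation given the history. Put
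$$v_t=v(e_t),\qquad \chi_t=\sigma_{v_t},\qquad x_t=\mathbb E_t[\chi_t],\qquad D_t=D_{e_t}.$$
Time integrals run over $[0,\zeta]$, and integrands are evaluated just before time $t$. The process $N$ has intensity $\chi_t$ given $\Sigma$, and intensity $x_t$ in its own filtration. We use three further properties.

**(E1)** Given $\Sigma$, the history up to time $t$ has likelihood $\mathbf 1[\sigma\equiv1\text{ on }R]\exp(-\int_0^t\chi_s\,\mathrm ds)$. Hence, between points,
$$\frac{\mathrm d}{\mathrm dt}\mathbb E_t[\varphi]=-\mathrm{Cov}_t(\varphi,\chi_t)$$
for any function $\varphi$ of $\sigma$. At a point, the law is conditioned on $\chi_t=1$.

**(E2)** By (E1) and Fact 2.1, the conditional law at any stopping time is again a colored model. In it, $R$ is contracted to the root and the couplings are the unscanned lengths. In particular, $x_t\in[1/2,1]$.

**(E3)** For bounded predictable $u$ and any $F=F(S)$,
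$$\mathbb E\Big[F\int u_t(\mathrm dN_t-\chi_t\,\mathrm dt)\Big]=\mathbb E\int u_t\chi_t\,D_tF\,\mathrm dt .$$
This is the Mecke formula [LP17], applied given $\Sigma$. Inserting a point at a location does not change whether or when that location is scanned, nor the value of $u$ there.

Define
$$\Gamma(S)^2=\sum_{e\text{ touching the cluster of }o}J_e\,(D_eF(S))^2=\int(D_tF)^2\,\mathrm dt,\qquad K=(1+W)^{1/6}.$$
Norms of $\Gamma$ are taken with respect to $\mu_J$. Passing to a conditional model as in (E2) can only decrease $W$ and $\Gamma$.

**Lemma 6.1 (Variance revealed by one cluster).** $\mathbf{Var}\big[\mathbb E_\zeta[F]\big]\le C_0K^2\,\mathbb E[\Gamma^2]$.

*Proof of Theorem 1.5.* Use induction on the number of vertices; the graph with no vertices is trivial. Given the history at time $\zeta$, the unscanned edges follow the random-cluster model on $G-R$. By induction,
$$\mathbf{Var}_\zeta[F]\le C_0K^2\sum_{e\text{ not touching }R}J_e\,\mathbb E_\zeta[(D_eF)^2].$$
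Take expectations, add Lemma 6.1, and use the law of total variance. ∎

It remains to prove Lemma 6.1. We first bound covariances with linear statistics of the colors. We then bound the effect of a change of measure, and finally sum over scales.

### 6.2 Linear statistics and the third moment

**Lemma 6.2.** *Let $a\in\mathbb R^V_{\ge0}$ and $\theta=-\mathbb E\big[(a\cdot\sigma-\mathbb E[a\cdot\sigma])^3\big]$. Then $\theta\ge0$, and*
$$|\mathrm{Cov}(F,a\cdot\sigma)|\le W^{1/6}\,\theta^{1/3}\,\|\Gamma\|_{3/2}.$$

*Proof.* Let $\mathbf 1_v$ be the unit vector at $v$. Along the exploration, solve
$$a(0)=a,\qquad \dot a(t)=u_t\mathbf 1_{v_t},\qquad u_t=\mathrm{Cov}_t\big(a(t)\cdot\sigma,\chi_t\big)/x_t .$$
By (E2) and Fact 2.1, this linear equation has bounded nonnegative coefficients. So $u$ is bounded and nonnegative.

By (E1), the quantity $\mathbb E_t[a(t)\cdot\sigma]$ has derivative $u_tx_t-u_tx_t=0$ between points, and it jumps by $u_t$ at a point. Therefore $g_t=a(t)\cdot\sigma-\mathbb E_t[a(t)\cdot\sigma]$ satisfies
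$$g_t=g_0-\int_0^tu_s(\mathrm dN_s-\chi_s\,\mathrm ds),\qquad \mathbb E_t[g_t\chi_t]=u_tx_t .\tag{5}$$

At the end, $g_\zeta=\sum_{v\notin R}a_v(\zeta)(\sigma_v-r)$. Given the history and $S$, this is a nonnegative combination of independent centered Bernoulli($r$) variables, one for each cluster. Each has third moment $r(1-r)(1-2r)\le0$. Hence
$$\mathbb E[Fg_\zeta]=0\qquad\text{and}\qquad \mathbb E[g_\zeta^3]\le0 .$$

By (5),
$$\mathbb E[g_\zeta^3]-\mathbb E[g_0^3]=\mathbb E\int\chi_t\big(3g_tu_t^2-u_t^3\big)\,\mathrm dt=2\,\mathbb E\int u_t^3x_t\,\mathrm dt .$$
Since $x_t\ge1/2$, we obtain $\theta\ge\mathbb E\int u_t^3\,\mathrm dt\ge0$.

Finally, (5), (E3) and Hölder's inequality give
$$|\mathbb E[Fg_0]|=\Big|\mathbb E\int u_t\chi_tD_tF\,\mathrm dt\Big|\le W^{1/6}\,\mathbb E\Big[\Big(\int u_t^3\,\mathrm dt\Big)^{1/3}\Gamma\Big]\le W^{1/6}\theta^{1/3}\|\Gamma\|_{3/2}.\qquad∎$$

### 6.3 Slowing down the exploration

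**Lemma 6.3.** *Let $\xi$ be predictable, with $0\le\xi\le1/2$ and $\int\xi^2x\,\mathrm dt\le1$. Let $\nu$ be the measure with the density $f$ in (3). Then*
$$|\mathbb E[F]-\mathbb E_\nu[F]|\le CW^{1/6}\|\Gamma\|_{15/8}.$$

We realize $\nu$ by overlooking some points during the exploration, and then restore those points gradually.

*Proof.* **Step 1: overlooking points.** For a predictable $c$ with values in $[0,3/4]$ and for $z\in[-1,5/4]$, set
$$a(t)=\int_0^tc_s\mathbf 1_{v_s}\,\mathrm ds,\qquad \mathcal M^z_t=\mathrm e^{z\,a(t)\cdot\sigma}\prod_{s\le t:\,\mathrm dN_s=1}(1-zc_s),\qquad \mathcal L_z=\mathbb E_\zeta[\mathcal M^z_\zeta].$$
Given $\Sigma$, the variable $\mathcal M^z_\zeta$ is the density (3) that changes the intensity to $(1-zc_t)\chi_t$. Thus $\mathbb E[\mathcal L_z]=1$.

Let
$$\hat x_t=\frac{\mathbb E_t[\chi_t\mathrm e^{a(t)\cdot\sigma}]}{\mathbb E_t[\mathrm e^{a(t)\cdot\sigma}]}.$$
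By Fact 2.1, $x_t\le\hat x_t\le1$. We choose $c$ by
$$1-c_t=(1-\xi_t)\,x_t/\hat x_t .$$
This is a differential equation for $a(t)$ with Lipschitz right side, and it gives $c_t\in[0,3/4]$.

By (E1), at a point $\mathbb E_t[\mathcal M^1_t]$ is multiplied by $(1-c_t)\hat x_t/x_t=1-\xi_t$. Between points, its logarithmic derivative is $x_t-(1-c_t)\hat x_t=\xi_tx_t$. Hence $\mathcal L_1=f$. From now on, write $a=a(\zeta)$.

**Step 2: restoring them.** Fix a complete history and $z\in[0,1]$, and let $b_e=\int c_t\mathbf 1[e_t=e]\,\mathrm dt$. Consider the colored model in which $R$ is contracted, each scanned edge has coupling $zb_e$, and the other edges keep their couplings. Write $\langle\cdot\rangle_z$ for expectation in this model, with the edges already found open added to $S$. In this model, the law of $\Sigma$ is its conditional law at time $\zeta$ tilted by $\mathrm e^{za\cdot\sigma}$.

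For every function $H$ of $S$,
$$\mathbb E\big[\mathcal L_z\langle H\rangle_z\big]=\mathbb E[H].\tag{6}$$
To see this, explore a sample of $\mu_J$ while overlooking a point met at time $t$ with probability $zc_t$, where $c_t$ is computed from the observed history. The pair consisting of $\Sigma$ and the observed history then has density $\mathcal M^z_\zeta$. Given this pair, the number of overlooked points on $e$ is Poisson with mean $zb_e\sigma_{v(e)}$. So the history has density $\mathcal L_z$, and given the history, $S$ has law $\langle\cdot\rangle_z$.

In particular, $\mathbb E_\nu\langle F\rangle_1=\mathbb E[F]$ and $\mathbb E_\nu\langle F\rangle_0=\mathbb E_\nu[F]$. Differentiating the Poisson means and the tilt gives
$$\frac{\mathrm d}{\mathrm dz}\langle F\rangle_z=\int c_t\langle\chi_tD_tF\rangle_z\,\mathrm dt+\mathrm{Cov}_{\langle\cdot\rangle_z}(F,a\cdot\sigma).$$
Let $\theta_z\ge0$ be the quantity in Lemma 6.2 for $a$ in the model $\langle\cdot\rangle_z$. Apply Hölder's inequality to the first term and Lemma 6.2 to the second:
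$$\Big|\frac{\mathrm d}{\mathrm dz}\langle F\rangle_z\Big|\le W^{1/6}\Big[\Big(\int c_t^3\,\mathrm dt\Big)^{1/3}+\theta_z^{1/3}\Big]\langle\Gamma^{3/2}\rangle_z^{2/3}.$$

Now define
$$\ell(z)=\log\mathcal L_z=\int\log(1-zc_t)\,\mathrm dN_t+\log\mathbb E_\zeta[\mathrm e^{za\cdot\sigma}].$$
On $[0,1]$,
$$-\ell'''(z)=2\int\frac{c_t^3}{(1-zc_t)^3}\,\mathrm dN_t+\theta_z\ge0.\tag{7}$$
Put $h(z)=\mathbb E_\nu[-\ell'''(z)]$. Under $\nu$ the intensity of $N$ is at least $1/4$. So $\mathbb E_\nu\int c_t^3\,\mathrm dt\le2h(z)$, and also $\mathbb E_\nu[\theta_z]\le h(z)$. Another use of Hölder's inequality yields
$$|\mathbb E[F]-\mathbb E_\nu[F]|\le3W^{1/6}\int_0^1h(z)^{1/3}\big(\mathbb E_\nu\langle\Gamma^{3/2}\rangle_z\big)^{2/3}\,\mathrm dz .\tag{8}$$

**Step 3: reflection.** Let $\psi(z)=\ell(z)-z\ell'(0)$. We claim that, for every history,
$$\psi(-1)\ge\psi(1).\tag{9}$$
For the terms of $\ell$ coming from points, this is the inequality $\log(1+c)-c\ge\log(1-c)+c$.

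For the color term, condition on $S$. The expectation of $\mathrm e^{z(a\cdot\sigma-\mathbb E_\zeta[a\cdot\sigma])}$ then factors over clusters. For $X\sim\mathrm{Bernoulli}(r)$ and $y\ge0$,
$$\mathbb E\,\mathrm e^{-y(X-r)}-\mathbb E\,\mathrm e^{y(X-r)}=2(1-r)\sinh(ry)-2r\sinh((1-r)y)\ge0,$$
because $r\ge1-r$ and $\sinh(y)/y$ is increasing. This proves (9).

Inequality (9) says that $2\ell'(0)\ge\ell(1)-\ell(-1)$. The $\nu$-expectation of the right side is a relative entropy, so $\mathbb E_\nu[\ell'(0)]\ge0$. Differentiating $\mathbb E[\mathcal L_z]=1$ at $z=1$ gives $\mathbb E_\nu[\ell'(1)]=0$. By (4), $\mathbb E_\nu[\ell(1)]\le\log\mathbb E[f^2]\le1$. Integrating by parts twice,
$$\int_0^1z(1-z)h(z)\,\mathrm dz=\mathbb E_\nu\big[2\ell(1)-\ell'(0)-\ell'(1)\big]\le2 .$$
Since $\int_0^1(z(1-z))^{-1/2}\,\mathrm dz=\pi$, Hölder's inequality gives
$$\int_0^1h(z)^{1/3}\,\mathrm dz\le2^{1/3}\pi^{2/3}\le3.\tag{10}$$

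**Step 4: changing measure.** By (7), $\psi'$ is concave on $[0,1]$. Also $\psi(0)=\psi'(0)=0$, so $\psi(z)\ge z^2\psi(1)$. By (9), $2\psi(1)\le\ell(1)+\ell(-1)$. With $\vartheta=z(1-z)/2\le1/8$, it follows that
$$\ell(z)\ge z\ell(1)-z(1-z)\psi(1)\ge z\ell(1)-\vartheta\big(\ell(1)+\ell(-1)\big).$$
Thus $\rho=f/\mathcal L_z$ satisfies $\rho\le f^{1-z+\vartheta}\mathcal L_{-1}^{\vartheta}$, where $0\le1-z+\vartheta\le1$. By Cauchy–Schwarz and (4),
$$\mathbb E[f\rho^4]\le\mathbb E\big[(1\vee f)^5(1\vee\mathcal L_{-1})^{1/2}\big]\le\big(2(1+\mathbb E[f^{10}])\big)^{1/2}\le C .$$
Hölder's inequality and (6) now give
$$\mathbb E_\nu\langle\Gamma^{3/2}\rangle_z=\mathbb E\big[\mathcal L_z\,\rho\,\langle\Gamma^{3/2}\rangle_z\big]\le\big(\mathbb E[f\rho^4]\big)^{1/5}\big(\mathbb E[\Gamma^{15/8}]\big)^{4/5}\le C\|\Gamma\|_{15/8}^{3/2}.$$
Substituting this and (10) into (8) proves the lemma. ∎

### 6.4 Summing over scales

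By martingale representation,
$$\mathbb E_t[F]=\mathbb E[F]+\int_0^t\gamma_s(\mathrm dN_s-x_s\,\mathrm ds)$$
for a predictable $\gamma$. Testing against predictable integrands and using (E3) identifies $\gamma$:
$$\gamma_tx_t=\mathbb E_t[\chi_tD_tF]+\mathrm{Cov}_t(F,\chi_t).\tag{11}$$
Let $A_t=\int_0^t\gamma_s^2x_s\,\mathrm ds$, so that $\mathbf{Var}[\mathbb E_\zeta[F]]=\mathbb E[A_\zeta]$. Put $p=15/8$.

**Lemma 6.4.** *For every $y>0$,*
$$\mathbb E[\min\{A_\zeta,y^2\}]\le \frac{y^2}{10}+CKy\,\|\Gamma\|_p .$$

*Proof of Lemma 6.1.* Decompose
$$A_\zeta=\sum_{k\in\mathbb Z}\mathbf 1[A_\zeta\ge4^k]\,\min\{A_\zeta-4^k,\;3\cdot4^k\}.$$
The process $A$ is continuous. At the first time it reaches $4^k$, apply Lemma 6.4 with $y^2=3\cdot4^k$ to the conditional model (E2).

Over all $k$ with $4^k\le A_\zeta$, the values of $y^2$ sum to at most $4A_\zeta$, and the values of $y$ sum to at most $4\sqrt{A_\zeta}$. Writing $\Gamma^*=\sup_t(\mathbb E_t[\Gamma^p])^{1/p}$, we get
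$$\mathbb E[A_\zeta]\le\tfrac25\,\mathbb E[A_\zeta]+CK\,\mathbb E\big[\sqrt{A_\zeta}\;\Gamma^*\big].$$
Since $p<2$, Doob's inequality with exponent $2/p$ gives $\|\Gamma^*\|_2\le C\|\Gamma\|_2$. Cauchy–Schwarz then yields $\mathbb E[A_\zeta]\le C_0K^2\,\mathbb E[\Gamma^2]$ for an absolute constant $C_0$. ∎

*Proof of Lemma 6.4.* Consider the times before $A$ reaches $y^2$, and divide them into
$$I_+=\{0\le\gamma_t\le10y\},\qquad I_-=\{-10y\le\gamma_t<0\},\qquad I_*=\{|\gamma_t|>10y\}.$$

**Small jumps.** Let $Q=\int_{I_+}\gamma_t^2x_t\,\mathrm dt\le y^2$ and $\xi=\gamma\mathbf 1_{I_+}/(20y)$. Then $0\le\xi\le1/2$ and $\int\xi^2x\,\mathrm dt\le1/400$. Under the corresponding measure $\nu$ the intensity is $(1-\xi)x$, so
$$\mathbb E[F]-\mathbb E_\nu[F]=\mathbb E_\nu\int\xi_t\gamma_tx_t\,\mathrm dt=\frac{\mathbb E_\nu[Q]}{20y}.$$
By (4), $\mathbb E[(1-f)^+]\le\frac12(\mathrm e^{1/400}-1)^{1/2}\le1/20$. Lemma 6.3 therefore gives
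$$\mathbb E[Q]\le\frac{y^2}{20}+\mathbb E_\nu[Q]\le\frac{y^2}{20}+CKy\|\Gamma\|_p .$$
The same argument applied to $-F$ handles $I_-$.

**Large jumps.** Let $w=|\gamma|\mathbf 1_{I_*}$. Then $\int w_t^2\,\mathrm dt\le2y^2$, and so $\int w_t\,\mathrm dt\le y/5$. Apply (11), and then Lemma 6.2 to the conditional model at time $t$ with $a=\mathbf 1_{v_t}$, for which $\theta\le1$. This gives
$$\mathbb E\int_{I_*}\gamma_t^2x_t\,\mathrm dt\le\mathbb E\int w_t|D_tF|\,\mathrm dt+W^{1/6}\,\mathbb E\int w_t\big(\mathbb E_t[\Gamma^{3/2}]\big)^{2/3}\,\mathrm dt .$$
By Cauchy–Schwarz, the first term is at most $\sqrt2\,y\,\mathbb E[\Gamma]$. By Hölder's inequality and the predictability of $w$, the last expectation is at most
$$\Big(\mathbb E\int w_t\,\mathrm dt\Big)^{1/3}\Big(\mathbb E\Big[\Gamma^{3/2}\int w_t\,\mathrm dt\Big]\Big)^{2/3}\le\frac y5\,\|\Gamma\|_{3/2}.$$
Adding the three contributions completes the proof. ∎
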